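# Calculation of the Higgs Boson Mass with a Proof of Complementarity at Weak Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the mass of the gauge-invariant Higgs bound state, with a proven error bound, in $SU(2)$ lattice gauge theory with one scalar doublet. For masses arbitrarily far below the cut-off and sufficiently weak coupling, the theory has a mass gap and is analytically connected to the confining theory. Below the two-$W$ threshold the Higgs boson is an isolated pole, whose position we obtain up to $O(g^4)$. Every ratio $1/2<m_H/m_W<2$ occurs in this phase.

---

Calmet and Fritzsch [1] treated the Higgs and $W$-bosons as bound states of a confining $SU(2)$ theory. They used the complementarity principle to relate the masses to one-loop graphs of the standard model, and found $m_H=129.6$ GeV. Such a calculation needs complementarity to hold for masses below the cut-off. It also needs the graphs to approximate the true bound-state masses. However, the classical proof of complementarity [2,3] reaches weak coupling only when the $W$ mass is large in cut-off units, and the identification of the masses [4] rests on perturbation theory. We prove both statements for the bosonic sector and then carry out the calculation.

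We work on a periodic four-dimensional lattice of unit spacing. The doublet is a quaternion $\Phi_x$, and each link $b=(x,y)$ carries a unit quaternion $U_b$. The action is

$$S=\frac4{g^2}\sum_\square(1-\mathrm{Re}\,U_\square)+\frac12\sum_b|\Phi_x-U_b\Phi_y|^2+\frac\lambda4\sum_x(|\Phi_x|^2-v^2)^2. \tag{1}$$

The confining theory has strong coupling and a positive squared mass, that is $v^2<0$. For $v^2>0$ the bound states are created by

$$H_x=\frac{|\Phi_x|^2-v^2}{2v},\qquad W_b=\frac{\mathrm{Im}(\bar\Phi_xU_b\Phi_y)}{vM_W}. \tag{2}$$

These are a singlet and a triplet of the custodial group, which multiplies $\Phi$ from the right. The tree-level masses $\omega_Y$, for $Y=H,W$, are given by

$$M_W=gv/2,\qquad M_H^2=2\lambda v^2,\qquad 2\sinh(\omega_Y/2)=M_Y. \tag{3}$$

An *observable* is a gauge-invariant polynomial in finitely many fields. Its connected correlation at rest is $G_O(t)=\sum_{\mathbf x}\langle O;O_{(t,\mathbf x)}\rangle$. For $G_W$ we take one component of $W_b$ on a spatial link.

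Let $0<\delta\le1/2$, $\omega_*=\min(\omega_H,\omega_W)$ and $\mu=\omega_*-\delta/4$. We shall show that there is an absolute constant $N_0$ such that the following holds whenever

$$\delta\le\omega_H,\omega_W\le\ln(1/\delta),\qquad 0<g\le\delta^{N_0}. \tag{4}$$

**(i)** Expectations of observables have an infinite-volume limit. Connected correlations decay exponentially, at rate at least $\mu$ along the axes. A path in parameter space, on which expectations stay analytic and the decay stays exponential, leads to the confining theory.

**(ii)** If $\omega_Y\le2\omega_*-\delta$, then for $t\ge0$

$$G_Y(t)=Z_Ye^{-m_Yt}+O(e^{-2\mu t}),\qquad Z_Y=\frac1{2\sinh\omega_Y}+O(g), \tag{5}$$

with $m_Y\le2\mu-\delta/4$. For $Y=H$, every custodial singlet observable has a correlation of this form, with the same $m_H$ and its own, possibly vanishing, residue.

**(iii)** These masses have asymptotic expansions $m_Y=\omega_Y+O(g^2)$ to all orders in $g^2$, given by the Feynman graphs of the elementary fields. The result for the Higgs boson is (26) below.

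Throughout, $K$ denotes a constant that may change from line to line and is bounded by a fixed power of $1/\delta$. The same holds for the constants in $O(\cdot)$. Constants that refer to a general observable may also depend on that observable and on $g$.

The proof first controls small perturbations of a free field up to the two-particle threshold. We then write (1) exactly as such a perturbation, locate the poles, and construct the path to the confining theory.

We begin with *the free field*. In the unitary gauge $\Phi_x=v+\sigma_x>0$ and $U_b=\exp(gA_b/2)$, where $A_b$ is imaginary and $\theta_b=g|A_b|/2<\pi$. We call sites and links *cells*, place each link at its midpoint, and measure distances in the maximum norm. The variable $\sigma$ or $A$ on a cell $c$ is denoted $u_c$.

The density of $u$ is proportional to $\prod_\alpha\mathcal M_\alpha e^{-S_\alpha}$, where $\alpha$ runs over sites, links and plaquettes. Here

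$$S_x=\frac{M_H^2}2\Big(\sigma_x+\frac{\sigma_x^2}{2v}\Big)^2,\qquad S_b=\frac12(\sigma_x-\sigma_y)^2+(v+\sigma_x)(v+\sigma_y)(1-\cos\theta_b), \tag{6}$$

and $S_\square$ is the plaquette term of (1). The measure factors are $\mathcal M_x=(1+\sigma_x/v)^3$, $\mathcal M_b=(\sin\theta_b/\theta_b)^2$ and $\mathcal M_\square=1$, the first two extended by zero outside the range of the variables. We write $|u|_\alpha$ for the Euclidean norm of the variables entering $S_\alpha$.

At fixed $M_H,M_W$, each $g^2S_\alpha$ is an analytic function of $gu$ alone, vanishing to second order at the origin. Let $Q_\alpha$ be the quadratic part of $S_\alpha$, and put $C_Y=(-\Delta+M_Y^2)^{-1}$. The Gaussian field $\psi$ with action $\sum Q_\alpha$ has covariance $C_H$ on sites and $(d^*d+M_W^2)^{-1}=C_W+M_W^{-2}dC_Wd^*$ on links. It therefore has the Stueckelberg form

$$\psi_x=\sigma_x,\qquad \psi_b=a_b+(d\vartheta)_b/M_W, \tag{7}$$

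where the components of $\phi=(\sigma,a,\vartheta)$ are independent scalar free fields. We denote the covariance of $\phi$ by $C$ and its expectation by $\mathbb E$.

To each plane $x_0=t$, with $t\in\mathbb Z+\frac14$, attach a complex number $z_t$ with $|z_t|\le e^\mu$. Define $C(z)_{ii'}$ by multiplying $C_{ii'}$ by all $z_t$ whose planes separate $i$ from $i'$. With $\gamma=\delta/8$, there is $1\le K_0\le K$ such that

$$\sup_i\sum_{i'}|C(z)_{ii'}|e^{\gamma|i-i'|}\le K_0,\qquad \mathrm{Re}\,C(z)\ge1/K_0. \tag{8}$$

For the first bound, use $C_Y(x)\ge0$ and

$$\sum_xC_Y(x)e^{y\cdot x}=\Big[M_Y^2-\sum_\nu(2\cosh y_\nu-2)\Big]^{-1}.$$

For $y=(\pm(\mu+\gamma),\pm\gamma,\pm\gamma,\pm\gamma)$ the bracket is at least $\delta^2/16$.

For the second bound, fix the spatial momentum. The free covariance is then $e^{-E|x_0-y_0|}/(2\sinh E)$, with $E\ge\mu+\delta/4$ and $\sinh E\le K$. After the deformation its numerator is $(1-N)^{-1}+(1-N^T)^{-1}-1$, where $N$ is the shift with weights $z_te^{-E}$. For a real vector $f$ put $f'=(1-N)^{-1}f$. The real part of the quadratic form of this numerator is

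$$\|f'\|^2-\|Nf'\|^2\ge\tfrac14(1-e^{-\delta/2})\|f\|^2.$$

This proves (8). For $z=1$ both bounds also hold on a torus.

We next consider *perturbations of this field*. A *polymer* $X$ is a finite set of cells connected by steps of length at most one. Let $F_X(\phi,j)$ be measurable in the fields on $X$, and polynomial in sources $j_n$ located in $X$, with $|j_n|\le1$. Put $\kappa=1/(6K_0^3)$ and

$$\mathcal Z(j,\eta)=\mathbb E\sum_{\{X\}\ \text{disjoint}}\ \prod_XF_X(\phi+\eta,j),\qquad \|F\|=\sup_c\sum_{X\ni c}\Gamma^{|X|}\sup_{\phi,j}e^{-\kappa|\phi|_X^2/4}|F_X|. \tag{9}$$

The constant $\Gamma$ is fixed below, and $|\eta_c|\le1/K_0$. We work either on a torus, or on the infinite lattice with the polymers restricted to a box.

Let $n$ be the number of field components on $X$. The function $e^{-\kappa|\phi|_X^2/2}F_X$ is integrable, so it has a bounded Fourier transform $\hat F_X(p)$. We write the remaining factor $e^{\kappa|\phi|_X^2/2}$ as a Gaussian average of $e^{q\cdot\phi}$. Parseval's formula then turns $\mathcal Z$ into the grand partition function of a gas of particles $\xi=(X,p,q)$. With $\zeta=p-iq$, their activity is

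$$d\nu(\xi)=\hat F_X(p)\,(2\pi\kappa)^{-n/2}\,e^{-|q|^2/2\kappa-\zeta C\zeta/2+i\zeta\cdot\eta}\,dp\,dq. \tag{10}$$

Overlapping particles are forbidden, and disjoint ones have the pair potential $\zeta C\zeta'$. In a box we deform this gas by replacing $C$ with $C(z)$, and by multiplying $F_X$ by $z_t^2$ for every plane that divides $X$.

By (8),

$$\mathrm{Re}\,\zeta C\zeta\ge\frac{|p|^2}{K_0}-2K_0|p||q|-K_0|q|^2\ge\frac{|p|^2}{2K_0}-\frac{|q|^2}{2\kappa}. \tag{11}$$

Let $2\beta(\xi)\ge0$ be the difference between the first and last expressions. Applying (11) to a sum of $\zeta$'s with disjoint supports shows that the real part of the total pair energy is at least $-\sum\beta(\xi_k)$.

Under this stability condition, Proposition 6.1(b) of [5], which allows complex potentials with a hard core, bounds the sum of connected Mayer graphs on $\xi_1,\dots,\xi_m$ by

$$\prod_ke^{\beta(\xi_k)}\sum_{\text{trees}}\ \prod_{(kl)}w(\xi_k,\xi_l). \tag{12}$$

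Here $w=1$ for overlapping particles and $w=|\zeta C\zeta'|$ otherwise.

Set $s(\xi)=\sum_{c\in X}(1+|\zeta_c|/K_0)$. The measure $e^\beta d|\nu|$ contains the damping $e^{-|p|^2/4K_0-|q|^2/4\kappa}$. Also $|e^{i\zeta\cdot\eta}|\le e^s$, and at most $|X|$ planes divide $X$. Integration over $p,q$ thus costs at most $K^{|X|}$, and we can fix $\Gamma\le K$ so that $\int_{X\ni c}e^{\beta+3s}d|\nu|\le\|F\|$. With (8) we get

$$\int w(\xi,\xi')\,e^{\gamma\,\mathrm{dist}(X,X')}\,e^{\beta(\xi')+2s(\xi')}\,d|\nu|(\xi')\le K\|F\|\,s(\xi)\le s(\xi), \tag{13}$$

provided $\|F\|\le1/K$, which we assume from now on.

Give each line of a tree the extra weight $e^{\gamma\,\mathrm{dist}}$ and each particle the extra weight $e^s$. The sum over all trees attached to a root $\xi$ is still at most $e^{s(\xi)}$. Indeed, if this holds up to some depth, the sum up to the next depth is at most the exponential of the left side of (13). Hence the Mayer series of $\ln\mathcal Z$ converges absolutely and is holomorphic in $F,z,j,\eta$. Since $\gamma\,\mathrm{diam}X\le s/2$, the clusters touching two cells $c,c'$ contribute at most $\|F\|e^{-\gamma|c-c'|}$.

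The extra weights also make the clusters of large diameter or large total $s$ uniformly negligible. The other clusters depend continuously on finitely many entries of $C$. For $z=1$, the derivatives of $\ln\mathcal Z$ therefore have the same limits on growing tori and on growing boxes, and the convergence is uniform in the parameters.

Let $\Pi$ be the matrix of second derivatives of $\ln\mathcal Z$ in $(j,\eta)$ at zero. Cauchy's estimate gives $|\Pi_{ii'}|\le K\|F\|e^{-\gamma|i-i'|}$. Extend $C$ by zero to the source indices, and define the one-particle irreducible kernel

$$\Sigma=\Pi(1+C\Pi)^{-1}. \tag{14}$$

The Neumann series gives $|\Sigma_{ii'}|\le K\|F\|e^{-\gamma|i-i'|/2}$ for all admissible $z$.

We improve this decay by Spencer's decoupling method [6]. Fix a plane $t$, and let a dot denote $\partial/\partial z_t$ at $z_t=0$. Particles divided by the plane have weight $O(z_t^2)$. At $z_t=0$ we therefore have $\mathcal Z=\mathcal Z_-\mathcal Z_+$, with one factor for each side, and

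$$\dot{\mathcal Z}/\mathcal Z=\sum_{i\in-,\ i'\in+}\dot C_{ii'}\,\partial_i\ln\mathcal Z_-\;\partial_{i'}\ln\mathcal Z_+.$$

Thus $C$ and $\Pi$ do not connect the two sides, and neither does $\dot\Pi-\Pi\dot C\Pi$. The same is then true of $\Sigma$ and of

$$\dot\Sigma=(1+\Pi C)^{-1}(\dot\Pi-\Pi\dot C\Pi)(1+C\Pi)^{-1}.$$

So for every plane separating $i$ from $i'$, the function $\Pi_{ii'}$ is divisible by $z_t$ and $\Sigma_{ii'}$ by $z_t^2$. We divide out these factors and apply the maximum principle on $|z_t|\le e^\mu$. At $z=1$ this yields

$$|\Pi_{ii'}|\le K\|F\|e^{-\mu|i_0-i_0'|-\gamma|i-i'|},\qquad |\Sigma_{ii'}|\le K\|F\|e^{-2\mu|i_0-i_0'|-\gamma|i-i'|/2}. \tag{15}$$

Both bounds pass to infinite volume.

We now bring *the gauge theory* into the form (9). The obstacle is that $S$ can be much smaller than its quadratic part when fields are large. We remove it by shrinking the integration variables near such fields.

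Let $\tau\le1/K$ be a small number, fixed below, and let $g\le\tau^3$. Until $\tau$ is fixed, $K$ does not depend on it. Call a cell *large* if $|u_c|>\tau^3/g$. Split the functional integral according to the set $P$ of large cells, and in each part substitute

$$\psi_c=\chi_cu_c,\qquad \chi_c=\min\{1,\ \tau e^{\tau\,\mathrm{dist}(c,P)}\}. \tag{16}$$

Let $O_n$ run over two copies of the translates of a given observable or multiplet, and let $\epsilon>0$. Up to a factor independent of $j$, the expectation $\langle\prod_n(1+\epsilon j_nO_n)\rangle$ is exactly

$$\mathbb E\sum_P\prod_\alpha T_\alpha^P\prod_n\big(1+\epsilon j_nO_n(u)\big),\qquad T^P_\alpha=\mathbf 1_\alpha^P\,\chi_\alpha^{-n_\alpha}\mathcal M_\alpha(u)\,e^{Q_\alpha(\psi)-S_\alpha(u)}. \tag{17}$$

Here $u=\psi/\chi$ with $\psi$ given by (7), and $n_\alpha=1,3,0$ for sites, links and plaquettes. The indicator $\mathbf 1^P_\alpha$ requires that the large cells of $\alpha$ be precisely those in $P$.

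Suppose first that $\alpha$ contains no cell of $P$, and let $\bar\chi\le1$ be the maximum of $\chi$ on $\alpha$. As $\chi$ varies on $\alpha$ by a factor at most $e^\tau$, we have $|\bar\chi u-\psi|_\alpha\le2\tau|\psi|_\alpha$. Hence $Q_\alpha(\psi)\le Q_\alpha(u)+K\tau|\psi|_\alpha^2$. Taylor's formula gives $|Q_\alpha(u)-S_\alpha(u)|\le K\tau^3|u|_\alpha^2\le K\tau|\psi|^2_\alpha$. Therefore

$$|T^P_\alpha|\le K\tau^{-3}e^{K\tau|\psi|_\alpha^2}. \tag{18}$$

Consider next the terms that contain a cell of $P$. We may assume that the variables lie in their range, since the product vanishes otherwise. Then all $S_\alpha\ge0$, and $S_x\ge M_H^2\sigma_x^2/8$. If $b\in P$ and both end points have $\sigma\ge-v/2$, then $S_b\ge M_W^2|A_b|^2/2\pi^2$. Otherwise one end point $x$ belongs to $P$, and $S_x\ge M_H^2v^2/32\ge|A_b|^2/K$. A site meets only eight links, so these terms have total action at least $K^{-1}\sum_P|u_c|^2$.

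On their cells $\chi\le2\tau$. Their $Q_\alpha(\psi)+\ln\mathcal M_\alpha$ therefore add up to at most $K(\tau^2+g)\sum_P|u_c|^2$. For small $\tau$ we conclude that

$$\prod_{\alpha\text{ meeting }P}|T_\alpha^P|\le\big(\tau^{-K}e^{-\tau^6/(Kg^2)}\big)^{|P|}. \tag{19}$$

Put $R=1+\tau^{-1}\ln\tau^{-1}$. If the centre of $\alpha$ is farther than $R$ from $P$, then $T^P_\alpha=T_\alpha^\emptyset$, which we write as $1+f_\alpha$. Expand the product of these factors and the product over the sources. Each resulting term is a collection of objects, and to each object we assign a ball:

- to a cell of $P$, the ball of radius $R+1$;
- to a factor $f_\alpha$, the ball of radius 1;
- to a factor $\epsilon j_nO_n$, a ball containing the fields on which it depends.

Group the balls into classes connected by overlaps. On the union $X$ of one class, $\chi$ is determined by the cells of $P$ in that class. The restriction that $f_\alpha$ be far from $P$ holds automatically between different classes. The weight thus factorizes over disjoint polymers. Defining $F_X$ as the sum over single classes with union $X$, we obtain (9).

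To bound $F$, choose $\kappa'=1/K$ such that $\kappa'\sum_\alpha|\psi|_\alpha^2\le\kappa|\phi|_X^2/8$, the sum being over the $\alpha$ whose unit balls lie in $X$. Then fix $\tau=1/K$ so that the exponent in (18) is at most $\kappa'|\psi|^2_\alpha/2$. Let $f_\alpha^{(n)}$ be the Taylor polynomial of degree $n$ in $g$ of $\mathcal M_\alpha e^{Q_\alpha-S_\alpha}-1$, so that $f^{(0)}_\alpha=0$. We have

$$|f_\alpha-f_\alpha^{(n)}|\le K_ng^{n+1}e^{\kappa'|\psi|_\alpha^2}. \tag{20}$$

If no cell of $\alpha$ is large, this is Taylor's formula, because the $g$-derivatives are bounded by polynomials times $e^{\kappa'|\psi|_\alpha^2/2}$. Otherwise $f_\alpha=-1$, and we use $1\le(g|\psi|_\alpha/\tau^3)^{n+1}$.

Observables are polynomially bounded and $\chi\ge\tau$. Their product is thus bounded by $e^{\kappa|\phi|^2_X/8}$ times a constant $K_O$ for each factor.

At most $K^m$ polymers of size $m$ contain a given cell, and each supports at most $K^m$ collections. Moreover $|X|$ is at most the total volume of the balls. It therefore suffices that each object remain small when multiplied by $(K\Gamma)^{\text{volume of its ball}}$. After this multiplication, a factor $f_\alpha$ gives $Kg$ and a source gives $K_O\epsilon$. By (18) and (19), a large cell gives $\exp(KR^4-\tau^6/(Kg^2))\le K_ng^{n+1}$.

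Hence $\|F\|\le Kg+K_O\epsilon$. This is small enough if $N_0$ is large and $\epsilon$ is small, and only $\epsilon$ depends on the observable. For distinct sources $\Pi_{nn'}=\epsilon^2\langle O_n;O_{n'}\rangle$. The existence of the limit and the decay in (i) now follow from the Mayer series and (15).

Let $F^{(n)}$ be the activity at $j=0$ built from the $f_\alpha^{(n)}$ alone, without large cells. It is holomorphic in $g$ for $|g|\le1/K_n$ and invariant under $(g,\phi)\to(-g,-\phi)$. Replacing one factor at a time in the preceding estimate gives

$$\|F|_{j=0}-F^{(n)}\|\le K_ng^{n+1}. \tag{21}$$

We can now locate *the poles*. Expression (17), with $\phi$ shifted by $\eta$, respects translations, reflections and custodial rotations. In infinite volume $\Pi$ and $\Sigma$ therefore respect them too. A singlet couples only to $\sigma$. At zero spatial momentum, a spatial component of $W$ couples only to the same component of $a$, by reflection of that spatial axis. For the same reasons these field components mix with no others.

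Write $\tilde\Sigma(E)=\sum_x\Sigma(0,x)e^{Ex_0}$, and likewise $\tilde G$. By (15), $\tilde\Sigma$ is holomorphic and bounded for $|\mathrm{Re}\,E|\le2\mu$. Inverting (14) gives

$$\epsilon^2\tilde G_O(E)=\tilde\Sigma_{jj'}(E)+\frac{\tilde\Sigma_{j\phi}(E)\,\tilde\Sigma_{\phi j'}(E)}{2\cosh\omega_Y-2\cosh E-\tilde\Sigma_Y(E)}, \tag{22}$$

where $\tilde\Sigma_Y$ is the diagonal entry of the relevant field component. It is $O(g)$, even, real for real $E$, and independent of the observable.

Suppose $\omega_Y\le2\omega_*-\delta$. Outside the discs of radius $\delta/8$ about $\pm\omega_Y$ modulo $2\pi i$, we have $|2\cosh\omega_Y-2\cosh E|\ge1/K$. By Rouché's theorem the denominator has exactly two zeros $\pm m_Y$ in the strip, modulo $2\pi i$. They are simple, and real by conjugation symmetry. They satisfy

$$4\sinh^2(m_Y/2)=M_Y^2-\tilde\Sigma_Y(m_Y). \tag{23}$$

Moving the contour of the inverse transform to $\mathrm{Re}\,E=2\mu$ gives the first formula of (5).

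For $O=H$ or $W$ we may take $\epsilon=1/K$. These operators differ from $\sigma$ and $A$ by at most $Kg(1+|u|_\alpha)^3$. So $F$ is within $O(g)$ of the activity built from the factors $\epsilon j\psi$ alone, for which the numerator in (22) equals $\epsilon^2$. This gives $Z_Y$ and proves (ii).

Since $\Sigma$ is bounded and holomorphic in $F$, (21) shows that replacing $F$ by $F^{(n)}$ changes $\tilde\Sigma_Y$ by $O(g^{n+1})$ throughout the strip. It changes the simple zero $m_Y$ by the same order. After this replacement the zero is holomorphic and even in $g$, and the integrand of (9) agrees with $\prod_\alpha\mathcal M_\alpha e^{Q_\alpha-S_\alpha}$ through order $g^n$. The coefficients of $\Sigma$ are therefore the ordinary self-energy graphs, including tadpoles. This proves (iii).

It remains to construct *the path to the confining theory*. It has three parts.

In the first part $g$ is fixed. Multiply the three terms of (1) by complex numbers within $g$ of 1. Estimates (18) and (19) persist, as does (20) for $n=0$. After rescaling $\Phi$ by $v$, these three numbers are local coordinates on parameter space, so expectations are analytic throughout (4). We may thus move to $M_H=M_W=M_0$, with $M_0$ a large absolute constant. This may require replacing $\delta$ by a fixed power of itself, which only enlarges $N_0$.

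In the second part we increase $g$ at fixed $M_0$, following [2]. Put $S_b^0=v^2(1-\mathrm{Re}\,U_b)$. We have $S_x=M_0^2H_x^2/2$ and $|\sigma_x|\le2|H_x|$, as well as $|\Phi_x\Phi_y-v^2|\le2v\max(|H_x|,|H_y|)$ and $v(1-\mathrm{Re}\,U_b)\le(2S_b^0)^{1/2}$. Together with $|1-U_\square|\le\sum_{b\in\square}|1-U_b|$, these give

$$|S_b-S_b^0|\le\frac{\text{const}}{M_0}(S_x+S_y+S_b^0),\qquad S_\square\le\frac4{M_0^2}\sum_{b\in\square}S_b^0 .$$

In the product measure with action $\sum S_x+\sum S_b^0$, the means of $e^{S_x/2}$ and $e^{S_b^0/2}$ are bounded uniformly in $g$. Indeed, each is continuous in $g$ and has finite limits at $0$ and $\infty$. Hence $e^{-(S_b-S_b^0)}-1$ and $e^{-S_\square}-1$ are $O(1/M_0)$ in any fixed $L^n$.

Each variable enters a bounded number of these factors. Hölder's inequality therefore bounds the mean of a product of $m$ of them by $(\text{const}/M_0)^m$. The hard-core polymer expansion [7] then converges for every $g$, also after small complex changes of the couplings. This gives analyticity and exponential decay.

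In the third part $g$ is large and $\lambda=g^2/8$. As reference we take the Haar measure times $e^{-\lambda|\Phi|^4/4}d^4\Phi$, under which $|\Phi|^2$ is of order $1/g$. For $|\lambda v^2|\le M_0^2/2$, all remaining Mayer factors are $O(1/g)$ in any fixed $L^n$, and the same expansion applies. We move $\lambda v^2$ from $M_0^2/2$ to $-M_0^2/2$. This completes the proof of (i).

We finally compute *the Higgs boson mass*. Through order $g^2$, the vertices containing $\sigma$ are

$$\sum_x\Big[\frac{M_H^2\sigma_x^3}{2v}+\frac{M_H^2\sigma_x^4}{8v^2}-\frac{3\sigma_x}v+\frac{3\sigma_x^2}{2v^2}\Big]+\frac{M_W^2}2\sum_b|A_b|^2\Big[\frac{\sigma_x+\sigma_y}v+\frac{\sigma_x\sigma_y}{v^2}\Big].$$

Let $p=(p_0,\mathbf 0)$ be the external momentum. Put $\hat k_\nu=2\sin(k_\nu/2)$, $l=k+p$ and $D_Y(k)=\hat k^2+M_Y^2$. With $\int$ the normalized integral over the Brillouin zone, define

$$I_Y=\int\frac1{D_Y(k)},\qquad J_Y=\int\frac1{D_Y(k)D_Y(l)},\qquad J'_W=\int\frac{\hat k_0^2}{D_W(k)D_W(l)}.$$

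The free vector field satisfies $4M_W^2\langle|A_b|^2\rangle=3+9M_W^2I_W$. The tadpoles, the contact graphs and the two bubbles then give, in this order,

$$\begin{aligned}-v^2\tilde\Sigma_H={}&-3\Big(\tfrac32M_H^2I_H+9M_W^2I_W\Big)+\Big[\tfrac32M_H^2I_H+3+(3+9M_W^2I_W)\big(1-\tfrac18\hat p^2\big)\Big]\\&-\tfrac92M_H^4J_H-6B+O(g^2),\end{aligned} \tag{24}$$

where, with $c_\nu=\cos(p_\nu/2)$,

$$B=\int\sum_{\nu,\rho}c_\nu c_\rho\frac{(M_W^2\delta_{\nu\rho}+\hat k_\nu\hat k_\rho)(M_W^2\delta_{\nu\rho}+\hat l_\nu\hat l_\rho)}{D_W(k)D_W(l)}.$$

We use the identities $2\sum_\nu c_\nu\hat k_\nu\hat l_\nu=\hat k^2+\hat l^2-\hat p^2$ and $\int D_W(l)/D_W(k)=1+\hat p^2(I_W-\frac18+\frac18M_W^2I_W)$. They reduce $B$ to

$$\begin{aligned}B={}&1-\tfrac1{16}\hat p^2(1+8I_W-M_W^2I_W)-\tfrac12\hat p^2M_W^2J_W'\\&+\tfrac14\big[(\hat p^2)^2+4\hat p^2M_W^2+12M_W^4-\hat p^2M_W^4\big]J_W.\end{aligned} \tag{25}$$

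Below threshold the integrals continue analytically to $p_0=i\omega_H$, where $\hat p^2=-M_H^2$. For example, $J_Y=\sum_xC_Y(x)^2e^{\omega_Hx_0}$ there. The terms without an integral cancel in (24). Inserting the result in (23), we obtain for $\omega_H\le2\omega_*-\delta$

$$\boxed{\begin{aligned}4\sinh^2\frac{m_H}2=M_H^2-\frac{3g^2}{8M_W^2}\Big[&2M_H^2I_H+(2M_H^2+12M_W^2)I_W+3M_H^4J_H\\&+(M_H^4-4M_H^2M_W^2+12M_W^4)J_W\\&+M_H^2M_W^2(2J_W'+M_W^2J_W-I_W)\Big]+O(g^4).\end{aligned}} \tag{26}$$

Here $m_H$ is the exact bound-state mass, and the remainder includes all nonperturbative effects.

To compare with [1], let the masses be small at fixed ratio. Put $\Lambda^2=16\pi^2\int1/\hat k^2$ and $L=\ln(\Lambda^2/M_W^2)$. The standard asymptotics are $16\pi^2I_Y=\Lambda^2-M_Y^2L+O(M_W^2)$ and $16\pi^2J_Y=L+O(1)$, with $J_W'$ bounded and with constants depending only on the ratio. The divergent part of the one-loop term is then

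$$-\frac{3g^2\Lambda^2}{32\pi^2M_W^2}(M_H^2+3M_W^2)-\frac{3g^2M_H^2}{64\pi^2M_W^2}(M_H^2-3M_W^2)\,L .$$

This is minus the continuum counterterm [8], as quoted in [1], at $m_Z=m_W$. The agreement is an independent check of (26). In [1] the counterterm is added to the constituent mass. In the theory (1) it has to be subtracted from the tree-level squared mass.

Our result also shows how much complementarity says about the value of $m_H$. Fix $m>0$ and $1/2<r<2$. For small $\delta$ and $g$, statement (ii) holds in both channels on a closed square of values $(\omega_W,\omega_H)$ centred at $(m,rm)$. The masses are continuous there. Indeed, $G_Y(t)$ is a uniform limit of continuous functions, and by (5) $m_Y$ is the uniform limit of $\ln[G_Y(t)/G_Y(t+1)]$. For small $g$ the map

$$(\omega_W,\omega_H)\mapsto(m+\omega_W-m_W,\ rm+\omega_H-m_H)$$

sends the square into itself. By Brouwer's theorem it has a fixed point, at which

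$$m_W=m,\qquad m_H=r\,m \tag{27}$$

exactly. By (i), all these theories lie in the same phase as the confining one.

The scalar bound state can thus be heavier than the vector one, as was argued in [1]. But the measured ratio $125.2/80.4\approx1.56$ [9] and the ratio $1.61$ of [1] both occur. Complementarity does not select either value. The figure of 129.6 GeV rests on the additional choices of equal constituent masses and of two different cut-offs.

Beyond the region of [2,3], a weak-coupling mass gap was proved for abelian Higgs models in [10] and by Chatterjee and Yakir [11]. The latter treat $U(1)$ with a scalar of fixed length and do not identify the decay rate. They remark that the squared mass may decrease like $1/\ln(1/g^2)$, whereas (4) allows a power of $g$. For non-abelian groups, [12,13] construct massive Gaussian scaling limits at fixed scalar length. These limits contain no Higgs particle and do not give exponential decay on the lattice.

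The equality of composite and elementary masses has been studied in perturbation theory [14] and by simulation [15]. Closest in method is the work of Misumi [16], who uses irreducible kernels and complex cuts to obtain poles in pure $SU(2)$ theory on a twisted $\mathbb R^2\times T^2$. To our knowledge, (i)–(iii) have not been proved before for a non-abelian Higgs model with masses below the cut-off.

Our theorem concerns the lattice theory without fermions or hypercharge. We have not estimated $N_0$, and we do not claim that (4) contains the physical coupling $g\approx0.65$. Equation (26) is therefore a controlled relation between bare and physical masses, and not a prediction in GeV.

## Acknowledgements

The separation of large and small fields about a Gaussian ground state goes back to [17], and was used for Higgs models in [10,11]. The gas (10) is a variant of the sine-Gordon transformation. The decoupling argument is adapted from [6], and the expansion about a product measure from [2].
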